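\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\bC}{\mathbf C}
\newcommand{\Hm}{\mathscr H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{\large\bf On the failure of the Bernstein theorem in Finsler space.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every Minkowski space of sufficiently large dimension contains an entire Finsler-minimal graph that is not a hyperplane. The bound on the dimension is universal: no symmetry, reversibility, or closeness to a Euclidean norm is assumed. For reversible metrics such graphs exist over every hyperplane, and there are singular area minimizing hypersurfaces. In addition, we show that the known Bernstein theorem in dimensions $m\le7$ is sharp for each nearly Euclidean metric, and that the Bernstein theorem fails in high dimensions for all Cartan integrands with a given ellipticity ratio.
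\end{abstract}

\section{Introduction}
\subsection{The Bernstein problem in Finsler geometry}
Entire minimal graphs in Euclidean $\R^{m+1}$ are hyperplanes for $m\le7$ \cite{simons}, but not for $m\ge8$ \cite{bdg}. The counterexample rests on the symmetries of the Simons cone, and it is natural to ask whether some Finsler structure restores the Bernstein theorem in high dimensions. In the present paper we show that none does.

A {\it Minkowski metric} on $\R^{m+1}$ is a positively $1$-homogeneous function $F$, smooth and positive away from the origin, for which $F^2$ has a positive definite Hessian. The {\it Finsler area} (in the sense of Busemann and Hausdorff) of a hypersurface with Euclidean unit normal $\nu$ is $\int\cA^F(\nu)\,d\Hm^m$, where
\begin{equation}\label{AF}
\cA^F(Z)=\frac{|Z|\,\Hm^m(B_1^m(0))}{\Hm^m(\{F\le1\}\cap Z^\perp)};
\end{equation}
see \cite[Theorem 2.2]{ovdm}. Its critical points are called {\it Finsler-minimal} \cite{shen}. More generally, a {\it Cartan integrand} will be an even, positively $1$-homogeneous function $\Phi$ that is smooth and positive away from the origin. It is {\it elliptic} if $D^2\Phi(Z)$ is positive definite on $Z^\perp$ for all $Z\ne0$. The graph of a function $u$ over a hyperplane is critical for $\int\Phi(\nu)$ if, in adapted orthonormal coordinates,
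\begin{equation}\label{EL}
\sum_{i,j}\Phi_{Z_iZ_j}(-\nabla u,1)\,u_{x_ix_j}=0.
\end{equation}
The graph is {\it entire} if $u$ is defined on the whole hyperplane.

Bernstein theorems for Finsler-minimal graphs were found by Souza, Spruck and Tenenblat \cite{sst} in Randers spaces, and by Cui and Shen \cite{cs} for $(\alpha,\beta)$-metrics $F(y)=|y|\phi(b\cdot y/|y|)$. Overath and von der Mosel \cite{ovdm} treated general metrics under the following assumption, which holds in particular if $F$ is reversible:
\begin{itemize}
\item[\bf (GA)] {\it $F_{\rm sym}(y):=\big[\frac12F^{-m}(y)+\frac12F^{-m}(-y)\big]^{-1/m}$ is again a Minkowski metric.}
\end{itemize}
They showed that (GA) makes $\cA^F$ elliptic \cite[Corollary 2.14]{ovdm}. From the work of Jenkins \cite{jenkins} and Simon \cite{simon77} they deduced the Bernstein theorem for $m\le3$, and for $m\le7$ if $F$ or $F_{\rm sym}$ is $C^3$-close to the Euclidean norm. Chen and Lan \cite{cl} have recently shown that $C^2$-closeness of the integrand suffices.

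In the negative direction, Simon \cite{simon89} constructed many entire solutions for the area integrand. Mooney \cite{mooney} and Mooney and Yang \cite{my} found elliptic integrands with non-affine entire solutions for $m=6$ and $m=4$, and Qian, Wang and Wei \cite{qww} found such integrands for all Lawson cones. A singular minimizer in $\R^4$ is due to Morgan \cite{morgan}. In all these examples the integrand has a large symmetry group and comes with an explicit minimizing cone. In our setting the integrand is prescribed, and neither a symmetry nor a minimizing cone is available.

\subsection{Main results}
{\bf Finsler-minimal graphs.}\, Our first result makes no assumption on the metric.

\begin{theorem}[Failure of the Bernstein theorem]\label{thm:main}
There is a number $m_0$ such that the following holds for every $m\ge m_0$ and every Minkowski metric $F$ on $\R^{m+1}$.
\begin{enumerate}
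\item[\rm (i)] There is a smooth entire Finsler-minimal graph that is not a hyperplane.
\item[\rm (ii)] If $F$ satisfies {\rm (GA)}, then there is such a graph over every hyperplane.
\end{enumerate}
\end{theorem}

Necessarily $m_0\ge8$. The proof gives no explicit value, and we do not know whether $m_0=8$ is possible. For the two classes of metrics mentioned above we do reach dimension eight.

\begin{theorem}[Dimension eight]\label{thm:eight}
Let $m\ge8$, and let $F$ be a Minkowski metric on $\R^{m+1}$ satisfying {\rm (GA)}. There is a non-affine entire Finsler-minimal graph
\begin{enumerate}
\item[\rm (i)] over every hyperplane, if $F$ or $F_{\rm sym}$ differs from $|\cdot|$ in $C^3(\Sph^m)$ by less than a positive constant depending only on $m$;
\item[\rm (ii)] over $b^\perp$, if $F(y)=|y|\phi(b\cdot y/|y|)$ with $b\neq0$.
\end{enumerate}
\end{theorem}

Thus the restriction $m\le7$ in \cite[Theorem 1.1 (ii)]{ovdm} is sharp for each individual metric near the Euclidean one.

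\bigskip\noindent
{\bf Singular minimizers.}\, A set $E$ of locally finite perimeter is a {\it $\Phi$-minimizer} in an open set if it minimizes $\int_{\partial^*E}\Phi(\nu)$ under compactly supported changes there. It is {\it entire} if the open set is the whole space.

\begin{theorem}[Singularities]\label{thm:sing}
Let $m\ge m_0$, and let $F$ be a Minkowski metric on $\R^{m+1}$ satisfying {\rm (GA)}. Then there is an entire $\cA^F$-minimizer whose boundary is singular exactly along an $(m-7)$-dimensional affine subspace.
\end{theorem}

\noindent
{\bf General Cartan functionals.}\, For integrands that need not come from a Finsler metric we obtain a dimension that depends only on the ellipticity ratio.

\begin{theorem}[Bounded ellipticity]\label{thm:cartan}
For every $\Lambda\ge1$ there is a number $m_1(\Lambda)$ with the following property. Let $m\ge m_1(\Lambda)$, and let $\Phi$ be a Cartan integrand on $\R^{m+1}$ such that the eigenvalues of $D^2\Phi(\nu)$ on $\nu^\perp$ lie in $[1,\Lambda]$ for all $\nu\in\Sph^m$. Then \eqref{EL} has a non-affine entire solution over every hyperplane.
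\end{theorem}

This does not contain Theorem \ref{thm:main}, since the ellipticity ratio of $\cA^F$ is unbounded, for example along smooth approximations of the maximum norm. All four theorems follow from the next one.

\begin{theorem}[Persistence]\label{thm:pers}
Let $N\ge8$ be even, and let $\Lambda\ge1$ satisfy
\begin{equation}\label{room}
4\Lambda(N-2)<(N-3)^2.
\end{equation}
There is $\eps=\eps(N,\Lambda)>0$ with the following property. Let $\Phi$ be an elliptic Cartan integrand on $\R^N\times\R$ whose horizontal part $\Psi:=\Phi(\cdot,0)$ satisfies
\begin{equation}\label{hyp}
|\Psi(\nu)-1|\le\eps,\qquad \Lambda^{-1}|\xi|^2\le D^2\Psi(\nu)[\xi,\xi]\le\Lambda|\xi|^2\qquad\text{for }\nu\in\Sph^{N-1},\ \xi\perp\nu.
\end{equation}
Then the following holds.
\begin{enumerate}
\item[\rm (i)] There is an entire $\Psi$-minimizer $E\subset\R^N$ whose boundary has exactly one singular point, and $E\times\R$ is an $L^1_{\rm loc}$-limit of subgraphs of solutions of \eqref{EL}.
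\item[\rm (ii)] Equation \eqref{EL} has a smooth non-affine solution on $\R^N$.
\end{enumerate}
\end{theorem}

Notice that $\eps$ does not depend on third derivatives of $\Psi$, and that the extension $\Phi$ is arbitrary.

\bigskip\noindent
{\bf Strategy of proofs and structure of the paper.}\,
In Section \ref{sec:radon} we combine Klartag's central limit theorem for convex bodies with the smoothing property of the spherical Radon transform. This gives a subspace on which $\cA^F$ is almost Euclidean in $C^2$.

For Theorem \ref{thm:pers} we follow the outline of Simon's method \cite{simon89}, also used in \cite{qww}: solve Dirichlet problems with large data, blow up, and show that the limit is finite everywhere. The individual steps have to be done differently here. In Section \ref{sec:necks} a linking condition and the theorem of Edelen and Spolaor \cite{es} keep one level set close to slowly rotating Simons cones over many scales. In Section \ref{sec:hardy} we use Hardy inequalities, which is where \eqref{room} enters, to show that this level set cannot fatten. The same inequalities yield a comparison lemma for approximate Jacobi fields, from which we obtain the finiteness of the limit. The theorems are proved in Section \ref{sec:proofs}.

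\section{Cartan functionals close to area}
\subsection{Radon transform and almost Euclidean sections}\label{sec:radon}

\begin{lemma}[Almost Euclidean sections]\label{lem:section}
For every $\eps>0$ there is $m(\eps)$ with the following property. If $m\ge m(\eps)$, $F$ is a Minkowski metric on $\R^{m+1}$ and $H$ is a linear hyperplane, then there is a linear injection $T:\R^9\to H$ with
$\|\cA^F\circ T-1\|_{C^2(\Sph^8)}\le\eps$.
\end{lemma}

\begin{proof}
Let $X$ be uniformly distributed in the convex body $K=\{F\le1\}$. On the subspace of those $Z\in H$ with $\mathbb E(Z\cdot X)=0$, choose a basis that is orthonormal for the form $\mathbb E(Z\cdot X)^2$. The scalar products of $X$ with these vectors form an isotropic log-concave random vector of dimension at least $m-1$. By \cite[Theorem 1.3]{klartag}, such vectors have $16$-dimensional marginals whose total variation distance from the standard Gaussian tends to zero, uniformly, as $m\to\infty$. So there is a linear injection $T_0:\R^{16}\to H$ such that the density $f$ of $T_0^tX$ is as close to the Gaussian in $L^1$ as we wish. Here $f(y)$ is a constant times the volume of $K\cap(T_0^t)^{-1}(y)$, and it is log-concave. Fubini's theorem and \eqref{AF} give, for $\xi\in\Sph^{15}$,
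\begin{equation}\label{radon}
\frac{\Hm^m(B^m_1(0))}{|K|\,\cA^F(T_0\xi)}=\int_{\xi^\perp}f=\int_{\Sph^{15}\cap\xi^\perp}\varrho,
\qquad\text{where }\varrho(\omega):=\int_0^\infty f(r\omega)r^{14}\,dr.
\end{equation}
Log-concave densities that converge to the Gaussian in $L^1$ converge locally uniformly, and by concavity along rays they have a common exponentially decaying majorant. Hence $\varrho$ is uniformly close to a fixed positive constant.

The spherical Radon transform on $\Sph^{n-1}$ multiplies harmonics of degree $l$ by numbers of size $O(l^{-(n-2)/2})$; see \cite[Section 3.4]{groemer}. Therefore the function \eqref{radon} is close to a fixed positive constant in the Sobolev space $H^7(\Sph^{15})$. Averaging the squared $H^7$-norm of the difference over all great $8$-spheres, we find one on which it is small. Since $H^7(\Sph^8)$ embeds into $C^2(\Sph^8)$, a multiple of the corresponding restriction of $T_0$ has the required property.
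\end{proof}

\subsection{Minimizers and necks}\label{sec:necks}
For a minimizer $E$ we write $\partial E$ for the support of its perimeter, and $\Int E$, $\ext E$ for the open sets of points of density one and zero. Balls $B_r$ are centred at the origin. We use the following standard facts on elliptic integrands.

\begin{itemize}
\item[(M1)] If $\Phi_j\to\Phi$ uniformly on the sphere, then $\Phi_j$-minimizers $E_j$ subconverge in $L^1_{\rm loc}$ to a $\Phi$-minimizer $E$, and the energy measures converge. By the density estimates, $\partial E_j\to\partial E$ locally in Hausdorff distance, and compact subsets of $\Int E$ or $\ext E$ eventually lie in $\Int E_j$ or $\ext E_j$, respectively. See \cite[Section 2]{dpm}.
\item[(M2)] Near a regular point of $\partial E$ the $\partial E_j$ are eventually single smooth graphs in two cases. If $\Phi_j=\Phi$, they converge smoothly \cite{ssa}. If $\Phi=|\cdot|$ and the $\Phi_j$ obey the Hessian bounds in \eqref{hyp}, they converge in $C^1$, because the constants in Figalli's $\eps$-regularity theorem \cite{figalli} depend only on the dimension and on these bounds.
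\item[(M3)] A smooth function $h$ with $\nabla h\ne0$ and $\tr(D^2\Phi(\nabla h)D^2h)>0$ has no local maximum on the boundary of a $\Phi$-minimizer. If $E\subset E'$ are minimizers and a regular point $p$ of $\partial E$ lies in $\partial E'$, then $E=E'$ near $p$. Indeed, $\partial E\subset\partial E'$ near $p$ by the maximum principle of \cite{sw}. So $E'\setminus E$ is a minimizer there with density zero almost everywhere on $\partial E$, and by \cite{sw} again its boundary misses $p$.
\item[(M4)] Subgraphs of solutions of \eqref{EL} are $\Phi$-minimizers. If $E\times\R$ is a $\Phi$-minimizer, then $E$ is a $\Phi(\cdot,0)$-minimizer.
\end{itemize}

Write $\R^N=\Pi^+\oplus\Pi^-$ with orthogonal subspaces of dimension $N/2$, and put
\[
q(x):=|x^+|^2-|x^-|^2,\qquad\bC:=\{q=0\}.
\]
The Simons cone $\bC=S_0$ belongs to a foliation of $\R^N$ by area minimizing hypersurfaces $S_\lambda$, $\lambda\in\R$, which are invariant under the rotations of $\Pi^+$ and of $\Pi^-$ \cite{bdg,hs}. For $\pm\lambda>0$ the leaf $S_\lambda=|\lambda|S_{\pm1}$ is smooth and lies in $\{\pm q>0\}$. Its end is a graph over $\bC$ of height
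\begin{equation}\label{leaf}
\pm|\lambda|^{1+\gamma}|x|^{-\gamma}(1+o(1)),\qquad\text{with }0<2\gamma<N-3;
\end{equation}
see \cite[Section 2]{es}. The boundary of a non-empty entire area minimizer contained in $\{q>0\}$ is some $S_\lambda$ with $\lambda\ge0$ \cite[Theorem 2.1]{hs}. We also need two deeper results.

\begin{theorem}[Edelen--Spolaor \cite{es}, Simon--Solomon \cite{siso}]\label{thm:es}
\begin{enumerate}
\item[\rm (i)] There is $\beta>0$ with the following property. If area minimizers $E_j$ in $B_{3/4}$ converge to $\{q>0\}$, then there are $a_j\to0$, rotations $O_j\to{\rm Id}$ and $\lambda_j,\eps_j\to0$ such that, for large $j$ and all $r\le1/8$, the set $\partial E_j\cap B_r(a_j)$ lies within $\eps_jr^{1+\beta}$ of $a_j+O_jS_{\lambda_j}$. At a singular point of $\partial E_j$ in $B_{1/4}$ the tangent cone is a rotation of $\bC$.
\item[\rm (ii)] An entire area minimizing boundary with tangent cone $\bC$ at infinity is congruent to some $S_\lambda$.
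\end{enumerate}
\end{theorem}

From now on $N$ and $\Lambda$ satisfy \eqref{room}, $\delta>0$ is small in terms of them, and $\Psi$ satisfies \eqref{hyp} with $\eps\le\delta$. The symbol $\varpi$ stands for positive quantities that depend only on $N,\Lambda,\delta$ and tend to zero with $\delta$. Its value may increase from one occurrence to the next. The letter $O$ denotes orthogonal maps.

\begin{definition}[Necks]\label{def:neck}
Let $(U^+,U^-)$ be a pair of disjoint open subsets of a domain in $\R^N$, and let $Z$ be the rest of the domain.
\begin{enumerate}
\item[\rm (i)] A ball $B_r(a)$ is a {\em $\delta$-neck} if, for some $O$, the set $Z\cap B_r(a)$ lies within $\delta r$ of $a+O\bC$, and if for both signs the sphere $\sigma^\pm:=(a+O\Pi^\pm)\cap\partial B_{r/2}(a)$ lies in $U^\pm$ and is not contractible in $U^\pm\cap\overline{B_{r/2}(a)}$.
\item[\rm (ii)] $Z$ is {\em $\rho$-minimal} in $B_r(a)$ if there is an area minimizer $E$ in $B_r(a)$ such that each point of $\overline{B_{3r/4}(a)}$ that lies in one of the sets $Z$, $\partial E$ has distance less than $\rho r$ from the other.
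\item[\rm (iii)] The pair is {\em conical at $(z,r)$} if, for some $O$, every point of $B_r(z)\cap(z+O\{\pm q>0\})$ at distance more than $\varpi r$ from $z+O\bC$ lies in $U^\pm$.
\end{enumerate}
The necks of a continuous function $u$ are those of the pair $(\{u>0\},\{u<0\})$.
\end{definition}

\begin{lemma}[Descent]\label{lem:descent}
For small $\delta$ there are $\theta,\rho\in(0,\delta)$ with the following property. If $B_1$ is a $2\delta$-neck and $Z$ is $\rho$-minimal in $B_1$, then there is $a$ with $|a|\le\varpi$ such that $B_\theta(a)$ is a $\delta$-neck, and the pair is conical at $(a,r)$ for $\theta\le r\le1/2$.
\end{lemma}

\begin{proof}
Rotate so that the cone of the given neck is $\bC$. Since $Z$ separates $\sigma^+$ from $\sigma^-$, it meets $\overline{B_{1/2}}$. So as $\delta\to0$ the minimizer in Definition \ref{def:neck} (ii), or its complement, tends to $\{q>0\}$ in $B_{3/4}$. Theorem \ref{thm:es} gives $a,O,\lambda$ with $|a|+|O-{\rm Id}|\le\varpi$ and
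\begin{equation}\label{close}
\dist(x,a+OS_\lambda)\le\rho+\varpi(|x-a|+\rho)^{1+\beta}\qquad\text{for }x\in Z,\ |x-a|\le1/10.
\end{equation}
The spheres $\sigma^\pm$ are homotopic in $\overline{B_{1/2}}\setminus Z$ to $(a+O\Pi^\pm)\cap\partial B_{1/10}(a)$. Choose $\theta<\delta$ with $\theta^\beta\le\delta$. Next choose $\lambda_0\in(0,\delta\theta)$ such that $S_\lambda$ lies within $\delta\theta/3$ of $\bC$ for $|\lambda|\le\lambda_0$. Finally put $\rho:=\delta\lambda_0$.

Suppose $\lambda\ge\lambda_0$. A point $x\in a+O\Pi^-$ has distance at least $c(N)(|x-a|+\lambda_0)$ from $a+OS_\lambda$. By \eqref{close} the disc $(a+O\Pi^-)\cap\overline{B_{1/10}(a)}$ misses $Z$. So $\sigma^-$ is contractible in $U^-\cap\overline{B_{1/2}}$, a contradiction. The case $\lambda\le-\lambda_0$ is excluded in the same way by $\sigma^+$.

Hence $|\lambda|<\lambda_0$. By \eqref{close}, $Z\cap B_r(a)$ lies within $\varpi r$ of $a+O\bC$ for $\theta\le r\le1/10$, and within $\delta\theta$ of it for $r=\theta$. We may thus shrink both spheres further, to radius $\theta/2$, without meeting $Z$. The new spheres are not contractible, because the old ones are not.
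\end{proof}

Applying the lemma repeatedly produces a {\it chain} of necks $B_{r_i}(a_i)$, $0\le i\le I$, with $r_i=\theta^i$. We have $|a_I-a_i|\le\varpi r_i$, and so
\begin{equation}\label{chain}
\text{the pair is conical at $(a_I,r)$ for $r_I\le r\le1/2$,}
\end{equation}
with $\varpi$ independent of $I$. If $I=\infty$, this holds for all $r\le1/2$ about the point $a_\infty:=\lim a_i$.

We call a hypersurface {\it almost conical at $(z,r)$} if its part in $B_{2r}(z)\setminus B_{r/2}(z)$ is a normal graph over the corresponding part of some cone $z+O\bC$, with height at most $\varpi r$ and slope at most $\varpi$.

\begin{lemma}[Regularity in necks]\label{lem:reg}
\begin{enumerate}
\item[\rm (i)] Let $(U^+,U^-)$ be conical at $(z,4r)$, and let $E$ be a $\Psi$-minimizer in $B_{4r}(z)$ that contains $U^+$ and misses $U^-$ there. Then $\partial E$ is almost conical at $(z,r)$.
\item[\rm (ii)] Let $E\ne\emptyset$ be an entire $\Psi$-minimizer such that, for all large $r$, the set $E\cap B_r$ lies within $\varpi r$ of some $O_r\{q>0\}$. Then $\partial E$ is almost conical at $(0,r)$ for all large $r$.
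\item[\rm (iii)] If $\Psi=|\cdot|$ in {\rm (ii)}, then $\partial E$ is congruent to some $S_\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) and (ii), rescale to $r=1$ and let $\delta\to0$. By (M1) and (M2) it suffices to see that every limit is a rotation of $\{q>0\}$. This is clear in (i). In (ii), use the hypothesis at radius $\varpi^{-1/2}r$, and take $r$ so large that $\partial E$ meets $B_{\delta r}$. After a rotation the limit is an entire area minimizer in $\{q>0\}$ with the origin in its boundary, so this boundary is $S_0$. In (iii), a tangent cone at infinity is close to a rotation of $\bC$, hence singular at its vertex, hence a rotation of $\bC$ by Theorem \ref{thm:es} (i). Now apply Theorem \ref{thm:es} (ii).
\end{proof}

\subsection{Hardy inequalities and their consequences}\label{sec:hardy}
The Jacobi operator of a smooth $\Psi$-stationary hypersurface $\Sigma$ with shape operator $\rm II$ is
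\[
L=\Div_\Sigma(\mathsf a\nabla\,\cdot\,)+V,\qquad \mathsf a=D^2\Psi(\nu),\quad V=\tr(\mathsf a\,{\rm II}^2)\ge0.
\]
The first inequality below is a perturbation of Carron's Hardy inequality on minimal submanifolds \cite{carron}.

\begin{lemma}[Hardy inequalities]\label{lem:hardy}
There is $c_0=c_0(N,\Lambda)>0$ such that the following holds for small $\delta$. Let $\Sigma,\Sigma'$ be smooth $\Psi$-stationary hypersurfaces that are almost conical about $z$, with the same cones, for all radii in some interval. Put $r=|x-z|$ and $d=\dist(\cdot,\Sigma')$. Then for Lipschitz functions $\varphi,\zeta$ with compact support in this range of radii,
\begin{align}
\int_\Sigma|\nabla\varphi|^2&\ge\Big(\frac{(N-3)^2}4-\varpi\Big)\int_\Sigma\frac{\varphi^2}{r^2},\label{H1}\\
\int_\Sigma \mathsf a[\nabla\varphi,\nabla\varphi]-V\varphi^2&\ge c_0\int_\Sigma\frac{\varphi^2}{r^2},\label{H2}\\
\int_\Sigma d^2|\nabla\zeta|^2&\ge c_0\int_\Sigma\frac{\zeta^2d^2}{r^2}.\label{H3}
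\end{align}
If the hypersurfaces are given in $B_1$, are almost conical up to $\partial B_1$, and satisfy $d\le\varpi(1-|x|)$, then $\zeta$ need not vanish near $\partial B_1$.
\end{lemma}

\begin{proof}
By convexity, \eqref{hyp} implies $|D\Psi(\nu)-\nu|\le\varpi$ on the sphere. So the first variation formula gives $|\int\Div_\Sigma Y|\le\varpi\int|\nabla Y|$ for vector fields $Y$ with compact support. For $Y=\varphi^2(x-z)/r^2$ we have
$\Div_\Sigma Y\ge(N-3)\varphi^2/r^2-2|\varphi||\nabla\varphi|/r$,
and \eqref{H1} follows from the Cauchy--Schwarz inequality.

Extend the unit normal of $\bC$ by the normalized gradient of $q/|x|^2$. The cones at consecutive dyadic radii are $\varpi$-close. Gluing their normal fields with a partition of unity, we obtain a smooth unit field $X$ with $|X-\nu|\le\varpi$ on $\Sigma$. Up to an error $\varpi/r$, its tangential derivative is a symmetric trace-free endomorphism of $T\Sigma$ with squared norm $(N-2)/r^2$. For an orthonormal tangent frame $(e_i)$, the energy of the hypersurface $\{p+w(p)X(p)\}$ is
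\[
J(w)=\int_\Sigma\Psi(\cN(w,\nabla w)),\qquad \cN(s,\pi):=\bigwedge_i\,(e_i+sD_{e_i}X+\pi_iX).
\]
Let $|s|/r+|\pi|\le\varpi$. Up to errors of size $\varpi$ we then have
\[
\cN=X,\qquad D\Psi(\cN)=X,\qquad r\cN_s=0,\qquad\cN_{\pi_i}=-e_i,\qquad r^2\cN_{ss}=-(N-2)X.
\]
Moreover $\cN_{\pi\pi}=0$, and $r\cN_{s\pi}$ is bounded and orthogonal to $X$. Write $|\varphi|_*=|\nabla\varphi|+|\varphi|/r$. For $|w|_*\le\varpi$ it follows that
\begin{equation}\label{hess}
J''(w)[\varphi_1,\varphi_2]=\int_\Sigma D^2\Psi(\cN)[\nabla\varphi_1,\nabla\varphi_2]-(N-2)\frac{\varphi_1\varphi_2}{r^2}+\text{error},
\end{equation}
where the error is at most $\varpi\int|\varphi_1|_*|\varphi_2|_*$. By \eqref{room}, \eqref{hyp} and \eqref{H1}, we get $J''(0)[\varphi,\varphi]\ge c\int|\varphi|_*^2$. Since $\Sigma$ is stationary, this is the second variation with normal speed $\varphi X\cdot\nu$, which proves \eqref{H2}.

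Finally, write $\Sigma'=\{p+wX\}$. Then $|w|_*\le\varpi$, and $|w|$ is comparable to $d$. Both hypersurfaces are stationary, so $\int_0^1J''(sw)[w,\zeta^2w]\,ds=0$. The test function $\zeta^2w$ is also admissible in the situation of the last sentence of the lemma, because it is Lipschitz and vanishes on $\partial B_1$. Every symmetric form $B$ satisfies
\[
B[\nabla w,\nabla(\zeta^2w)]=B[\nabla(\zeta w),\nabla(\zeta w)]-w^2B[\nabla\zeta,\nabla\zeta].
\]
Hence \eqref{hess} gives
\[
(\Lambda^{-1}-\varpi)\int|\nabla(\zeta w)|^2-(N-2+\varpi)\int\frac{\zeta^2w^2}{r^2}\le C\int w^2|\nabla\zeta|^2,
\]
and \eqref{H3} follows from \eqref{H1} and \eqref{room}.
\end{proof}

The next result says that two minimizers which enclose a neck and approach each other quickly at the outer end must coincide.

\begin{proposition}[No gap]\label{prop:gap}
For small $\delta$ there is $\eps_1\in(0,\delta)$ such that the following holds if $\eps\le\eps_1$. Let $E\subset E'$ be $\Psi$-minimizers in $B_1$, let $B_1$ be a $2\delta$-neck of the pair $(\Int E,\ext E')$, and put $d=\dist(\cdot,\partial E')$. Assume one of the following.
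\begin{enumerate}
\item[\rm (A)] $|E'\setminus E|\le\eps_1$, and in $B_1\setminus B_{1/16}$ both boundaries are almost conical, with $d\le\varpi(1-|x|)$ on $\partial E$.
\item[\rm (B)] $E$ and $E'$ are entire, the pair is conical at $(0,r)$ for all $r\ge1/2$, and $\int_{\partial E\setminus B_1}d^2/|x|^2<\infty$.
\end{enumerate}
Then $E=E'$, and for some $z$ the pair is conical at $(z,r)$ for all $r\le1/2$.
\end{proposition}

\begin{proof}
By (M1) there is $\eta_1=\eta_1(\delta)>0$ such that, for small $\eps_1$, the set $Z$ of the pair is $\rho$-minimal in every ball $B_r(a)$ with
\begin{equation}\label{thin}
|(E'\setminus E)\cap B_r(a)|<\eta_1r^N.
\end{equation}
Build a chain of necks by Lemma \ref{lem:descent}, up to the first index $I$ at which \eqref{thin} fails. If there is none, let $I=\infty$ and $r_I=0$. Put $z=a_I$. By \eqref{chain}, Lemma \ref{lem:reg} and the hypotheses, both boundaries are almost conical about $z$ outside $B_{r_I}(z)$.

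Let $s>r_I$, with $s<1/8$ in case (A). We use \eqref{H3} with $\zeta=0$ on $B_s(z)$ and $\zeta=1$ outside $B_{2s}(z)$. In case (B) this is justified by a second cut-off at infinity, whose contribution tends to zero. We obtain
\begin{equation}\label{fast}
\int_{\partial E\setminus B_{2s}(z)}\frac{d^2}{|x-z|^2}\le Cs^{N-1}.
\end{equation}
If $I=\infty$, we let $s\to0$ and get $d\equiv0$. Then $E=E'$, and the last assertion is \eqref{chain}.

Suppose that $I<\infty$ along a sequence with $\eps_1\to0$. In case (A) we have $\eta_1r_I^N\le\eps_1$, so $r_I\to0$. In both cases we rescale $B_{r_I}(z)$ to $B_1$ and obtain, in the limit, two nested entire area minimizers. They are distinct because \eqref{thin} fails, and they satisfy \eqref{fast} for $s>1$. By Lemma \ref{lem:reg} (iii) their boundaries have the form $a+OS_\lambda$ and $a'+O'S_{\lambda'}$. If $a+O\bC\ne a'+O'\bC$, then $d$ is bounded below on a fixed proportion of every large dyadic annulus. Otherwise they are different leaves of one foliation, and $d\ge c|x|^{-\gamma}$ far out by \eqref{leaf}. Since $2\gamma<N-3$, the integral in \eqref{fast} diverges in both cases, a contradiction.
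\end{proof}

For the last lemma of this section let $\Sigma$ be smooth, $\Psi$-stationary, and almost conical at $(0,r)$ for all $r\ge r_0/4$. Put $\Sigma_r=\Sigma\cap\partial B_r$. This set is connected, with intrinsic diameter at most $Cr$.

\begin{lemma}[Comparison]\label{lem:comp}
Let $s\ge r_0$, let $R/s$ be a power of $2$, and divide $D=\Sigma\cap\{s\le|x|\le R\}$ into dyadic annuli $A_i$. Let $f,g>0$ be smooth on $D$ with $|\nabla\log f|+|\nabla\log g|\le C_0/|x|$. Suppose that there are numbers $\omega_i\ge0$ with $\sum\omega_i\le c_0/2$ such that
\[
|Lg|\le\omega_i\,g/|x|^2\quad\text{on }A_i,
\]
and that $f$ either satisfies the same inequalities or is identically $1$. Put $\cE(r)=\int_{\Sigma\cap\{r<|x|<2r\}}f^2/|x|^2$. There is $C_1=C_1(\Psi,C_0)$ such that, if $\cE(\ell s)\ge C_1\cE(s)$ for some $\ell\in[4,R/2s]$, then
\[
\max_{\Sigma_s}f/g\le C(\Psi,C_0,\ell)\,\max_{\Sigma_R}f/g.
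\]
\end{lemma}

\begin{proof}
For $\varphi\in H^1_0(D)$ we have
\begin{equation}\label{WH}
\int_Df^2\varphi^2/|x|^2\le C\int_Df^2|\nabla\varphi|^2.
\end{equation}
If $f\equiv1$, this is \eqref{H1}. Otherwise apply \eqref{H2} to $f\varphi$; its left side equals $\int f^2\mathsf a[\nabla\varphi,\nabla\varphi]-\varphi^2fLf$.

Let $\cL=f^{-2}\Div(f^2\mathsf a\nabla\,\cdot\,)$. We have $\cL(g/f)=(fLg-gLf)/f^2$, and $L1\ge0$. So $h:=\log(f/g)$ satisfies $\cL h\ge-2\omega_i/|x|^2$ on $A_i$.

Let $b_i\in H_0^1(D)$ solve $-\cL b_i=|x|^{-2}1_{A_i}$. Testing with $b_i$ and using \eqref{WH} gives $\int_Df^2b_i^2/|x|^2\le C\int_{A_i}f^2/|x|^2$. On $A_i$ and its neighbours $f$ is comparable to a constant. Local boundedness for divergence form equations \cite[Chapter 8]{gt} therefore gives $b_i\le C$ on $A_i$. By the maximum principle, $0\le b_i\le C$ on $D$.

Let $\psi$ solve $\cL\psi=0$ with $\psi=1$ on $\Sigma_s$ and $\psi=0$ on $\Sigma_R$. Let $\zeta$ be a standard cut-off that equals $1$ on $\Sigma_s$ and vanishes outside $B_{2s}$. Comparison with $\zeta$ gives $\int f^2|\nabla\psi|^2\le C\cE(s)$. Then \eqref{WH} for $\psi-\zeta$, together with local boundedness, yields $\psi^2\le C\cE(s)/\cE(\ell s)\le1/4$ on $\Sigma_{\ell s}$ if $C_1$ is large.

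Multiply $g$ by a constant so that $\max_{\Sigma_R}h=0$. We may assume that $\bar h:=\max_{\Sigma_s}h$ is positive. By the maximum principle, $h\le2\sum\omega_ib_i+\bar h\psi$. On $\Sigma_{\ell s}$ this and the gradient bounds give $\bar h-C\log\ell\le C+\bar h/2$, which bounds $\bar h$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}
{\bf A singular minimizer.}\, We fix $\delta$ so small, in terms of $N$ and $\Lambda$, that the results of Section 2 apply to the finitely many quantities $\varpi$ below. This determines $\theta$, $\rho$ and $\eps_1$. The number $\eps\le\eps_1$ is chosen in the following proof.

\begin{proof}[\sc Proof of Theorem \ref{thm:pers} (i)]
The function $q$ satisfies the bounded slope condition on $\partial B_1$. So for $j\in\mathbb N$ there is a smooth solution $u_j$ of \eqref{EL} in $B_1$ with boundary values $jq$ and Lipschitz constant at most $C(N)j$; see \cite{gt}. Along a subsequence, $u_j/j\to v$ uniformly on $\overline{B_1}$. If $|\{v=c\}|=0$, then the subgraphs of $u_j-jc$ converge to $\{v>c\}\times\R$. By (M1) and (M4), and by taking monotone limits in $c$, the sets $\{v>c\}$ and $\{v\ge c\}$ are $\Psi$-minimizers for every $c$. Applying (M1) to $\{v>c'\}$ as $c'\downarrow c$ and as $c'\uparrow c$ shows that
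\[
\Int\{v>c\}=\{v>c\},\qquad\ext\{v\ge c\}=\{v<c\}.
\]

Let $\sigma^\pm=\Pi^\pm\cap\partial B_{1/2}$. Let $\tau(v)$ be the supremum of $\min v$ over all continuous discs in $\overline{B_{1/2}}$ that fill $\sigma^+$. This number depends continuously on $v$ in the uniform norm. By definition $\sigma^+$ is not contractible in $\{v>\tau(v)\}\cap\overline{B_{1/2}}$. The spheres $\sigma^\pm$ are linked in $\partial B_{1/2}$, so any two discs that fill them in $\overline{B_{1/2}}$ intersect. Hence $\sigma^-$ is not contractible in $\{v<\tau(v)\}\cap\overline{B_{1/2}}$. Put
\[
\tau=\tau(v),\qquad E=\{v>\tau\},\qquad E'=\{v\ge\tau\}.
\]
We claim that Proposition \ref{prop:gap} (A) applies if $\eps$ is small.

Let $v_0$ be a uniform limit of such functions $v$, for integrands with $\eps\to0$. For all but countably many $c\in(-1,1)$ the set $\{v_0>c\}$ is area minimizing. The closure of its boundary meets $\partial B_1$ only in the orbit $\{q=c\}$, which lies in one leaf $S_\lambda$. By the strong maximum principle \cite{simon87}, applied to the foliation, the whole boundary lies in this leaf. Letting $c\to0$ from both sides, we see that $v_0$ has the sign of $q$, and so $\tau(v_0)=0$. Consequently, as $\eps\to0$, we have $\tau\to0$, and $\{v=\tau\}$ lies in arbitrarily small neighbourhoods of $\bC$. So for small $\eps$ the ball $B_1$ is a $\delta/2$-neck of $v-\tau$, and $|E'\setminus E|\le\eps_1$.

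It remains to control the boundaries near $\partial B_1$. Put $\hat q=q/|x|^2$, $y=1-|x|$, and
\[
h_\pm=\pm(\hat q-\tau)-\delta y+Ay^2\qquad\text{on the collar }0\le y\le\delta/2A.
\]
Near $\bC$ the vector $\nabla\hat q$ has length about $2$, is orthogonal to $\nabla y$, and differs from $\pm\nabla h_\pm$ by at most $\delta$. So $\tr(D^2\Psi(\nabla h_\pm)D^2h_\pm)>0$ there, for a suitable $A=A(N,\Lambda)$. On $\{v=\tau\}$ we have $h_\pm=0$ at the outer edge of the collar, and $h_\pm<0$ at the inner edge if $\eps$ is small. By (M3),
\[
|\hat q-\tau|\le\delta y\qquad\text{on the part of $\partial E\cup\partial E'$ in the collar.}
\]
Thus in each ball $B_{y(x)/2}(x)$ centred on $\{\hat q=\tau\}$ in the collar, both boundaries lie in a slab of relative width $C\delta$ and separate its two sides. By (M1) and (M2) they are graphs of slope at most $\varpi$ over $\{\hat q=\tau\}$. For small $\eps$, (M1) and (M2) give the same in the rest of $B_1\setminus B_{1/32}$. The claim follows.

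Proposition \ref{prop:gap} now gives
\begin{equation}\label{null}
|\{v=\tau\}|=0,
\end{equation}
and a point $z$ about which $\partial E$ is almost conical at all small radii. Any blow-up of $E$ at $z$ is an entire $\Psi$-minimizer. By Lemma \ref{lem:reg} its boundary is smooth and almost conical at every radius, so it is singular exactly at the origin. A diagonal sequence of rescalings of the $u_j$ gives the last assertion of (i).
\end{proof}

\noindent
{\bf An entire solution.}\, From here on constants may depend on $\Phi$.

\begin{proof}[\sc Proof of Theorem \ref{thm:pers} (ii)]
{\it Step 1: The blow-up.} There is $\eta\in(0,|B_1|)$ such that $\{u=0\}$ is $\rho$-minimal in $B_r(a)$ whenever $u$ solves \eqref{EL} there and
\begin{equation}\label{steep}
|\{|u|<r/\eta\}\cap B_r(a)|<\eta r^N.
\end{equation}
Indeed, rescale and let $\eta\to0$. The subgraphs converge to a cylinder over a $\Psi$-minimizer, and by (M1) the zero sets converge to its boundary. This boundary is $\rho$-minimal, as observed at \eqref{thin}, and $\rho$-minimality is an open condition.

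Put $\bar u_j=u_j-j\tau(u_j/j)$. For large $j$ the ball $B_1$ is a $\delta$-neck of $\bar u_j$. Build a chain of necks up to the first index $I_j$ at which \eqref{steep} fails. This index is finite. Otherwise \eqref{chain} would force $\bar u_j$ and $\nabla\bar u_j$ to vanish at $a_\infty$, and \eqref{steep} would fail on small necks. Moreover $I_j\to\infty$, because $|\{|\bar u_j|<1/\eta\}|\to0$ by \eqref{null}.

Let $B_r(a)$ be the last neck, and set $\hat u_j(x)=\bar u_j(a+rx)/r$. These solutions are defined on balls that exhaust $\R^N$. For $0\le i\le I_j$ they have $\delta$-necks of radius $\theta^{-i}$ whose centres have norm at most $\varpi\theta^{-i}$. Their pairs are conical about the origin at all radii between $1$ and $\theta^{-I_j}/2$.

The subgraphs of the $\hat u_j$ subconverge to an entire $\Phi$-minimizer $G\subset\R^N\times\R$, whose horizontal slices decrease with the height $t$. As $t\to+\infty$ and $t\to-\infty$ the slices tend to sets $P$ and $Q$, which are entire $\Psi$-minimizers by (M1) and (M4). Since \eqref{steep} fails for $\hat u_j$ on $B_1$,
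\begin{equation}\label{PQ}
P\times\R\subset G\subset Q\times\R,\qquad|Q\setminus P|\ge\eta.
\end{equation}

We will show that $P=\emptyset$. The same argument for the solutions $-\hat u_j(-x)$ gives $Q=\R^N$. Granting this, (M1) shows that the $\hat u_j$ are locally uniformly bounded. By the interior gradient estimate for \eqref{EL} \cite{simon76} and elliptic regularity, they subconverge to a smooth entire solution $u$. Conicality at $(0,1)$ gives $u\ge0$ on one origin-symmetric open set and $u\le0$ on another. So if $u$ were affine it would vanish identically. This is excluded by \eqref{steep} on the necks of radius $1/\theta$.

Suppose from now on that $P\ne\emptyset$.

\medskip
{\it Step 2: The height of $G$ over $P\times\R$.} Compact subsets of $\Int P$ eventually lie in $\{\hat u_j>0\}$. So Lemma \ref{lem:reg} (ii) applies to $P$, and there is $r_0\ge1$ such that $\Sigma:=\partial P$ is almost conical at $(0,r)$ for $r\ge r_0/4$. Elliptic regularity gives scale-invariant bounds of all orders there. With the outer normal $\nu$ of $P$ put
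\[
w(p,t):=\inf\{s\ge0:(p+s\nu(p),t)\notin\Int G\}\in[0,\infty].
\]
Choose points $p_r\in\Sigma_r$ for $r\ge r_0$, and write $W(r,t)=w(p_r,t)$. This function is non-increasing in $t$ and tends to zero as $t\to\infty$.

Suppose that $W(r,t)/r$ is sufficiently small. Then, on a neighbourhood of the {\it block}
\[
\{p\in\Sigma:r/2\le|p|\le2r\}\times[t-r,t+r],
\]
$w$ is smooth with small scale-invariant norms, and its normal graph lies in $\partial G$. To see this, rescale by $r$ and let $W/r\to0$. The limit of $G$ contains the limit of $P\times\R$ and touches it at a regular point. By (M3) the two coincide near the whole block, and (M2) applies.

On such a block $w$ and $-\partial_tw$ are non-negative solutions of linear elliptic equations with scale-invariant bounds on the coefficients. The terms in the equation of $w$ other than $Lw$ are at least quadratic or contain a $t$-derivative. Harnack's inequality and Schauder estimates thus give, on the block,
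\begin{equation}\label{block}
w\asymp W,\qquad|\partial_tw|\asymp|\partial_tW|,\qquad r|\nabla w|\le CW,\qquad r^2|Lw|\le C\Big(\frac{W^2}r+r|\partial_tW|\Big),
\end{equation}
where $W$ is evaluated at $(r,t)$ and $\asymp$ means comparability. These estimates extend to any bounded number of adjacent blocks if $W/r$ is small in terms of that number.

\medskip
{\it Step 3: The height cannot decay quickly.} Let $s_l\ge1$ and $t_l\le0$. Suppose that $P/s_l\to P'$ and $(G-(0,t_l))/s_l\to G'$, and let $Q'$ be the limit of the slices of $G'$ as $t\to-\infty$. Suppose also that $\partial Q'$ contains the normal graph of a function $w'=o(|x|)$ over the end of $\partial P'$. We claim that
\begin{equation}\label{slow}
P'=Q'\qquad\text{or}\qquad\lim_{r\to\infty}\int_{\partial P'\cap\{r<|x|<2r\}}\frac{w'^2}{|x|^2}=\infty.
\end{equation}

Choose $j(l)$ growing fast and put $\tilde u_l(x)=\hat u_{j(l)}(s_lx)$. By (M1), $\tilde u_l$ is eventually positive on each compact subset of $\Int P'$. Since $t_l\le0$, it is eventually negative on each compact subset of $\ext Q'$. Hence Lemma \ref{lem:reg} (ii) applies to $P'$ and to the complement of $Q'$. Far out, therefore, $\partial Q'$ equals the graph of $w'$, the pair $(\Int P',\ext Q')$ is conical, and its set $Z$ is a layer of thickness $o(|x|)$.

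Along a subsequence there are arbitrarily large balls $B_r(a)$, with $|a|\le\varpi r$, that are limits of $\delta$-necks of the $\tilde u_l$. The $\tilde u_l$ change sign across the layer. So for large $r$ the set $Z\cap B_r(a)$ lies within $2\delta r$ of the limit cone, and the limit spheres lie in $\Int P'$ and $\ext Q'$. A contraction of one of them would, after a small similarity, contract the corresponding sphere of $\tilde u_l$. Hence $B_r(a)$ is a $2\delta$-neck.

If $P'\ne Q'$, then Proposition \ref{prop:gap} (B) shows that $\int w'^2/|x|^2$ diverges at infinity. Now \eqref{H3}, with a fixed inner cut-off and an outer cut-off on $\{r<|x|<2r\}$, gives \eqref{slow}.

In particular $W>0$ everywhere. Otherwise \eqref{block} gives $w\equiv0$, and \eqref{slow} with $s_l=1$, $t_l=0$ contradicts \eqref{PQ}.

\medskip
{\it Step 4: The height grows sublinearly.} For $f\equiv1$ we have $\cE(r)\asymp r^{N-3}$, so Lemma \ref{lem:comp} applies with a fixed $\ell$. Whenever $g=w(\cdot,t)$ satisfies its hypotheses between the radii $r$ and $Mr$, with $M\ge2\ell$, we get $W(Mr,t)\le C_2W(r,t)$, where $C_2$ does not depend on $M$. Fix a power of two $M\ge\max\{2\ell,C_2^2\}$. By \eqref{block} there is a small $\kappa>0$ such that
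\begin{equation}\label{step}
W(r,t)\le\kappa r,\quad r|\partial_t\log W(r,t)|\le\kappa\qquad\Longrightarrow\qquad W(Mr,t)\le M^{1/2}W(r,t).
\end{equation}

Now assume only that $W(r,t)\le\kappa r$, and let $J$ be a large constant. Either \eqref{step} applies at some height in $[t,t+Jr]$, or $W(r,t+Jr)\le e^{-\kappa J}W(r,t)$. Using monotonicity in the first case and \eqref{block} in the second, we get $W(Mr,t+Jr)\le M^{1/2}W(r,t)$. Call the numbers $M^ir_0$, $i\ge0$, {\it grid radii}. By iteration,
\begin{equation}\label{top}
W(r,t+Jr)\le(r/r_0)^{1/2}\,W(r_0,t)\qquad\text{for all large $t$ and all grid radii $r$.}
\end{equation}

Let $R\to\infty$ through grid radii. By \eqref{top} and \eqref{block} we have, for each fixed $i\ge0$,
\begin{equation}\label{outer}
W(R/M^i,t)\asymp W(R,0)=o(R)\qquad\text{uniformly for }|t|\le2R,
\end{equation}
with constants depending on $i$. Using \eqref{top} with $t=R/2$ for $r\le R/2J$, and \eqref{outer} for the remaining radii, we also find
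\begin{equation}\label{linger}
\max\{W(r,R)/r:r\le R\text{ a grid radius}\}\to0.
\end{equation}

\medskip
{\it Step 5: Comparison of a high and a low slice.} Let $\kappa'\le\kappa$ be a small constant, to be fixed below. For $|t|\le2R$ let $s(t)$ be the least grid radius such that $W(r,t)\le\kappa'r$ for all grid radii $r\in[s(t),R]$. It is non-increasing in $t$. By \eqref{outer}, $s(t)/R\to0$ uniformly.

By \eqref{block} and \eqref{outer} we have $|\log(W(r,t)/W(R,0))|\le C\log(2R/r)$ for these radii. Since $W$ is monotone in $t$, summation over the grid radii gives
\[
\sum_{r\le R}(r/R)^{1/2}\int_{\{|t|\le2R,\ s(t)\le r\}}|\partial_t\log W(r,t)|\,dt\le C.
\]
So there are $t^+\in[R,2R]$ and $t^-\in[-2R,-R]$ such that, with $s:=s(t^-)\ge s(t^+)$,
\begin{equation}\label{good}
r|\partial_t\log W(r,t^\pm)|\le C_3(r/R)^{1/2}\qquad\text{for all grid radii }r\in[s,R].
\end{equation}
Fix $i_0$ with $C_3M^{-i_0/2}\le\kappa'$, and put
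\[
R'=R/M^{i_0},\qquad f=w(\cdot,t^-),\qquad g=w(\cdot,t^+)\le f.
\]
By \eqref{step}, $W(r,t^-)/r\le\kappa'(s/r)^{1/2}$ for grid radii in $[s,R']$. Together with \eqref{block} and \eqref{good} this shows that
\[
\frac{|Lf|}f+\frac{|Lg|}g\le\frac{C\kappa'}{|x|^2}\Big[\Big(\frac s{|x|}\Big)^{1/2}+\Big(\frac{|x|}{R'}\Big)^{1/2}\Big]\qquad\text{for }s\le|x|\le R',
\]
where $C$ does not depend on $\kappa'$ or $R$. We fix $\kappa'$ so small that these errors satisfy $\sum\omega_i\le c_0/2$, as required in Lemma \ref{lem:comp}.

Next, there is $c>0$ independent of $R$ such that
\begin{equation}\label{low}
W(s,t^-)\ge cs.
\end{equation}
If $s>r_0$, this follows from $W(s/M,t^-)>\kappa's/M$ and \eqref{block}. If $s=r_0$, it follows from $W(r_0,t^-)\ge W(r_0,0)>0$.

Pass to a subsequence along which $P/s\to P'$ and $(G-(0,t^-))/s\to G'$. The functions $f(s\,\cdot)/s$ converge locally smoothly on $\{|x|\ge1\}$ to a function $w'$ with $0<w'\le C|x|^{1/2}$. Since $s/R\to0$, \eqref{good} and \eqref{block} show that the limit height is independent of $t$, first on the blocks centred at $t=0$ and then, block by block, for all $t$. So in the notation of Step 3, $\partial Q'$ contains the graph of $w'$, and $P'\ne Q'$. By \eqref{slow} there is a fixed $\ell\ge4$ such that $f$ satisfies $\cE(\ell s)\ge C_1\cE(s)$ for all large $R$ in the subsequence. Lemma \ref{lem:comp} and \eqref{outer} now give
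\[
\frac{W(s,t^-)}{W(s,t^+)}\le C\max_{\Sigma_{R'}}\frac fg\le C',
\]
with $C'$ independent of $R$. But the left side tends to infinity by \eqref{low} and \eqref{linger}. This contradiction shows that $P=\emptyset$.
\end{proof}

\noindent
{\bf Finsler area and general Cartan functionals.}\, We use the following reduction. Let $\Phi$ be a Cartan integrand on $\R^{m+1}$, let $e$ be a unit vector, and let $T:\R^N\to e^\perp$ be a linear injection. Put $\Phi_T(\xi,s)=\Phi(T\xi+se)$. If $u$ solves \eqref{EL} for $\Phi_T$, then by the chain rule $u\circ T^t$ solves \eqref{EL} for $\Phi$ over $e^\perp$. If $u$ is entire and non-affine, then so is $u\circ T^t$. Moreover, $\Phi_T$ is elliptic if $\Phi$ is.

\begin{proof}[\sc Proof of Theorem \ref{thm:main}]
The numbers $N=8$ and $\Lambda=1.04$ satisfy \eqref{room}. By Lemma \ref{lem:section} there is $m_0$ with the following property. For $m\ge m_0$, every $F$ and every hyperplane $H$, there is a linear injection $T_9:\R^9\to H$ such that $\cA^F\circ T_9$ is elliptic and satisfies \eqref{hyp}, with $\eps=\eps(8,1.04)$, on every $8$-dimensional subspace.

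For (i), take any $H$ and any unit vector $e$ in the image of $T_9$. Let $T$ be the restriction of $T_9$ to the $8$-dimensional space $T_9^{-1}(e^\perp)$. Then $(\cA^F)_T$ is elliptic, being a linear reparametrization of $\cA^F\circ T_9$. For (ii), let $H=e^\perp$ be the given hyperplane, and let $T$ be the restriction of $T_9$ to $\R^8$. Then $(\cA^F)_T$ is elliptic by (GA). In both cases Theorem \ref{thm:pers} (ii) and the reduction give the required graph.
\end{proof}

\begin{proof}[\sc Proof of Theorem \ref{thm:eight}]
By (GA) the integrand $\cA^F$ is elliptic. In case (i) it is as close to $|\cdot|$ in $C^3(\Sph^m)$ as we wish; see \cite[Lemma 2.5 and the proof of Theorem 1.1 (ii)]{ovdm}. In case (ii), $F$ is invariant under the rotations that fix $b$, so $\cA^F$ is a multiple of $|\cdot|$ on $b^\perp$. In both cases Theorem \ref{thm:pers} (ii) applies with $N=8$ and $\Lambda=1.04$, if we take for $T$ a suitable multiple of an isometry into the given hyperplane.
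\end{proof}

\begin{proof}[\sc Proof of Theorem \ref{thm:sing}]
Take $T$ as in the proof of Theorem \ref{thm:main} (ii), and let $E\subset\R^8$ be given by Theorem \ref{thm:pers} (i). By the reduction, the set $\{x+te:x\in e^\perp,\ T^tx\in E,\ t\in\R\}$ is a limit of subgraphs of solutions of \eqref{EL} for $\cA^F$. By (M4) and (M1) it is an entire $\cA^F$-minimizer. Its singular set is an affine subspace of dimension $(m-8)+1$.
\end{proof}

\begin{proof}[\sc Proof of Theorem \ref{thm:cartan}]
Choose an even $N\ge8$ that satisfies \eqref{room}. The restriction $h$ of $\Phi$ to a great circle satisfies $1\le h+h''\le\Lambda$. Since $\Phi$ is even, $2h(0)=\int_0^\pi(h+h'')(s)\sin s\,ds$. So $\Phi$ is a norm with $1\le\Phi\le\Lambda$ on $\Sph^m$. Let $e^\perp$ be the given hyperplane, and let $m$ be large in terms of $\Lambda$. By Milman's form of Dvoretzky's theorem \cite{ms}, there are an isometry $T:\R^N\to e^\perp$ and a number $\mu\in[1,\Lambda]$ such that $|\Phi\circ T/\mu-1|\le\eps(N,\Lambda)$ on $\Sph^{N-1}$. The horizontal part of $\Phi_T/\mu$ satisfies \eqref{hyp}. Theorem \ref{thm:pers} (ii) and the reduction complete the proof.
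\end{proof}

\end{document}
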